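# On Slice $\mathbb R^4$'s and Their Ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the smoothings of $\mathbb R^4$ obtained by attaching Casson handles to the complement of slice discs for a link. We show that such a manifold stays exotic under blow-ups if and only if the components whose Casson handles have an eventually positive branch do not form an unlink. We then twist Casson handles by torus surgeries and assign to every set of primes a smoothing of $\mathbb R^4$ that embeds in the standard one. Different sets give non-diffeomorphic manifolds. The same construction gives continuum many smoothings of the interior of any compact smooth 4-manifold with nonempty boundary, and in particular of $Y\times\mathbb R$ for every closed 3-manifold $Y$.

---

The failure of the smooth $h$-cobordism theorem for simply connected 4-manifolds can be confined to an open subset that is homeomorphic, but not diffeomorphic, to $\mathbb R^4$, see [DF] and [BG]. These subsets, the ribbon $\mathbb R^4$'s, are assembled from a link and a few signed trees. This paper describes how such data control the smooth structure at infinity. Manifolds and maps are smooth unless we say otherwise, and a *blow-up* is a connected sum with $\overline{\mathbb{CP}}{}^2$.

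Let $L\subset S^3$ be a link bounding disjoint discs in $B^4$, and let $X_0$ be the exterior of the discs. Attach a Casson handle to the 0-framed meridian of each component and delete the boundary. The resulting manifold $R$ is homeomorphic to $\mathbb R^4$ by [F] and is called a *slice* $\mathbb R^4$. Ribbon $\mathbb R^4$'s, including the generalized ones of [B], are of this form.

We exhaust $R$ by compact manifolds $X_j$, each consisting of $X_0$, the first $j$ levels of the Casson handles, and collars. The framed circles to which the next level is attached are the *tips*. By [C], $X_j$ is the exterior of slice discs for a link $L_j$. One obtains $L_j$ from $L_{j-1}$ by replacing each component with parallel copies, one for each kink, and taking untwisted Whitehead doubles. Thus $\partial X_j$ is the 0-surgery on $L_j$, the tips are the 0-framed meridians, and a 2-handle attached to a tip erases a component.

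There are two problems: to decide which of these manifolds are exotic, and to tell the exotic ones apart. For the first, Bižaca [B, Theorems 6 and 7] treated the links that come from $h$-cobordisms. He showed that a positivity condition on the Casson handles characterizes the ribbon $\mathbb R^4$'s associated to stably non-product $h$-cobordisms, and that these are exotic. For knots, Gadgil [Gd] proved exoticness when the Casson handle has sufficiently many positive kinks. Eli, Hom and Lidman [EHL] proved it for every nontrivial slice knot with the simplest positive Casson handle. They also proved it for Whitehead doubles of such knots with any Casson handle that has a positive branch. Theorem 3 below gives a necessary and sufficient condition for stable exoticness, for all links, discs and Casson handles.

For the second problem, the uncountable family of [DF] comes from a counting argument that does not say which members differ. Countably many examples are distinguished in [EHL], and further ones in [EW]. Theorem 6 gives an explicit continuum of pairwise non-diffeomorphic examples, built with twisted Casson handles. It also applies to any collared end. Infinitely many smoothings of $Y\times\mathbb R$ were found in [BE] and again in [EHL]. Uncountably many were known under additional hypotheses, such as the definiteness conditions in [G3], but to our knowledge not for all $Y$.

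**Definition 1.** As in [B], a Casson handle is *positive* if its signed tree has an infinite branch, starting at the root, with only positive edges. It is *eventually positive* if some infinite branch has only finitely many negative edges. We denote by $L^+$ the sublink of $L$ formed by the components with eventually positive Casson handles. Exchanging the signs defines $L^-$.

**Definition 2.** An oriented smoothing of $\mathbb R^4$ is *stably exotic* if it has a compact subset that cannot be separated from the end by a smooth 3-sphere, even after finitely many blow-ups.

**Theorem 3.** *A slice $\mathbb R^4$ is stably exotic if and only if $L^+$ is not an unlink. In particular, it is exotic unless both $L^+$ and $L^-$ are unlinks.*

Here the empty link counts as an unlink. The last assertion follows from the first by reversing the orientation.

The proof needs one lemma for each sign of kink. Negative kinks are removed by blowing up, as in [B] and [BG], but we must keep track of the resulting disc.

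**Lemma 4.** *Let $T$ be a Casson tower with a negative edge on every branch, and let $h$ be the 2-handle obtained by attaching 2-handles to its tips. After finitely many blow-ups of $T$, its attaching circle bounds an embedded disc in the blown-up tower. In the blown-up $h$ this disc is standard: up to a diffeomorphism fixing the attaching region, it is the core of $h$, and the blow-ups are made away from it.*

*Proof.* We use induction on the height. Each positive kink of the first level carries a lower tower of the same kind. The standard discs in those towers give 2-handles that cancel the positive kinks. What remains is a neighborhood of the core of $h$ with local negative kinks added.

A local kink is a connected sum with an immersed sphere made of two transverse discs and a Hopf band. Blow up its double point. The two discs become oppositely oriented fibers of the normal bundle of the exceptional sphere. Together with the Hopf band they bound the 3-ball that lies over an arc in that sphere. So the resolved sphere is unknotted and the resolved disc is standard. ∎

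By König's lemma, a Casson handle that is not positive begins with a tower to which Lemma 4 applies.

For positive kinks we use $\widehat{HF}(Y;\eta)$, with coefficients in the Novikov field over $\mathbb Z/2$ twisted by a real 1-cycle $\eta$. Cobordism maps are summed over spin$^c$ structures. They are defined up to units and obey the composition law [JZ]. The surgery exact triangle holds with these coefficients when $\eta$ misses the surgery curve, and so does the pairing theorem of [LOT] when $\eta$ misses the gluing torus.

Let $E_\pm$ be the exterior in $S^1\times S^2$ of the Whitehead double, with positive or negative clasp, of a circle $S^1\times\{pt\}$. Let $b\subset E_\pm$ be a parallel circle. The manifold $E_\pm$ is a punctured torus bundle, and it contains a closed torus meeting $b$ once. By the symmetry of the Whitehead link, 0-surgery on a Whitehead double of a link $L'$ consists of the exterior of $L'$ and one copy of $E_\pm$ for each component. The curves $b$ are the meridians. For a knot $J\subset S^3$, surgery on $b\#J$ with framing $t$ turns $E_\pm$ into the exterior of the $t$-twisted double $D_\pm(J,t)$, respecting meridian and longitude.

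Suppose that $Y=N\cup E_\pm$ is closed and oriented and that $\eta$ misses $b$. Let
$$F_{J,t}:\widehat{HF}(Y;\eta)\to\widehat{HF}(Y_{J,t};\eta)$$
be the map induced by the 2-handle along $b\#J$ with framing $t$. We write $O$ for the unknot. The next lemma says that a chain of positive kinks is as good as an arbitrarily negative framing. The idea of computing such maps from ranks in an exact triangle is taken from [EHL].

**Lemma 5.** *Suppose that $\tau(J)=1$ and that $J$ bounds a disc in $B^4$ with exactly one double point, which is positive. Then $\ker F_{J,0}=\ker F_{O,-n}$ for every $n\ge4$.*

*Proof.* By the adjunction inequality, only spin$^c$ structures with $c_1$ trivial on the torus dual to $b$ contribute. Each extends uniquely over the 2-handle, and no two give the same structure at the other end. So the kernels can be compared one spin$^c$ structure at a time.

In the cobordism for $(J,0)$, the curve $b$ bounds a disc with one positive double point. Blow up that point and $n-4$ further points of the disc. A neighborhood of the resulting disc is a $(-n)$-framed 2-handle on $b$. By the blow-up formula and the composition law [OS], $F_{J,0}$ factors through $F_{O,-n}$. It remains to show that the two maps have the same rank.

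For any knot $K$, put $d(K,t)=\dim\widehat{HF}(Y_{K,t};\eta)$. The exact triangle gives
$$2\operatorname{rank}F_{K,t}=\dim\widehat{HF}(Y;\eta)+d(K,t)-d(K,t+1).\tag{1}$$
Assume that $t\le2\tau(K)-2$, as is the case for both $(J,0)$ and $(O,-n)$. Hedden's calculation [H, Theorem 1.2], together with its mirror image, gives three facts about $D_\pm(K,t)$ and $D_\pm(K,t+1)$. They have the same $\tau$. The rank of $\widehat{HFK}$ of the first exceeds that of the second by 4. Their differentials $d_2$ vanish.

These knots have genus at most one. So $d_2=0$ and the symmetry of the knot complex let us change basis until the differential, modulo $UV$, is $U\Phi+V\Psi$. The relation $\partial^2=0$ in the full complex gives $\Phi^2=\Psi^2=0$ and $\Phi\Psi=\Psi\Phi$. A graded module over this exterior algebra is a direct sum of zigzags and of free modules of rank one, which we call squares. Since $\Phi$ and $\Psi$ each have one-dimensional homology, there is exactly one zigzag. The genus bound shows that it is determined by $\tau$, and that every square lies in Alexander gradings $1,0,0,-1$.

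Ignoring Maslov gradings, the complex of $D_\pm(K,t)$ is therefore that of $D_\pm(K,t+1)$ plus one square. By [LOT, Chapter 11], the type D structures of the two exteriors differ by a summand $\square$ that is independent of $K$ and $t$. After surgery, $\eta$ is homologous to a cycle $\eta_N\subset N$ that is also independent of $K$ and $t$, because the meridian and the push-off of $b$ become null-homologous in the knot exterior. The pairing theorem gives
$$d(K,t)-d(K,t+1)=\dim H_*\big(\widehat{CFA}(N;\eta_N)\boxtimes\square\big).$$
The ranks now agree by (1). ∎

*Proof of Theorem 3.* Suppose first that $L^+$ is an unlink. Any compact set lies in some $X_j$. The Casson handles on the tips of $X_j$ that descend from $L-L^+$ are not positive. After blow-ups, Lemma 4 provides 2-handles on these tips, and we add them to $X_j$. The new boundary is 0-surgery on an unlink, so it also bounds a 1-handlebody $H$.

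Let $W$ be the cobordism formed by a collar and the next level of kinky handles on the remaining tips. The spine of $H$ is a graph that is null-homotopic in $H\cup W$. Hence $H$ lies in a smooth ball in the interior of $H\cup W$. The boundary of that ball lies in $W$ and separates $X_j$ from the end. So $R$ is not stably exotic.

Now suppose that $L^+$ is not an unlink. Choose $j\ge1$ so large that every component of $L^+$ has a descendant in $L_j$ whose tip carries a positive Casson handle. Let $b_1,\dots,b_m$ be all the tips of $X_j$ that carry positive Casson handles. Choose $l$ so that Lemma 4 applies to the towers in $X_l$ on the other tips. We show that $X_l$ cannot be separated from the end by a sphere. Assume that it can, inside a blow-up of $X_k$.

Blow up further, and let $X'$ be the union of $X_j$ and the 2-handles given by Lemma 4. Then $Y=\partial X'$ is 0-surgery on a Whitehead double of a link $L'$, with meridians $b_1,\dots,b_m$. The link $L'$ contains an iterated Whitehead double of $L^+$, so it is not an unlink.

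Enlarge $X_k$ as follows. In the tower on each $b_i$ choose a positive branch, and attach a $(-1)$-framed 2-handle to its tip. Attach 0-framed 2-handles to all other tips of $X_k$. The tower on $b_i$ becomes a 4-ball whose attaching circle is a knot $J$, an iterated positive Whitehead double of the right-handed trefoil. By [H], $\tau(J)=1$, so $J$ satisfies the hypotheses of Lemma 5. Since the discs of Lemma 4 are standard, the complement of $X'$ in the enlarged manifold is a blow-up of the cobordism $W_J$ formed by 0-framed 2-handles on $b_1\#J,\dots,b_m\#J$. Thus *a blow-up of $W_J$ contains a 3-sphere separating its two boundary components.*

We contradict this with a symplectic filling, following [Gd]. Each unknotted split component of $L'$ gives a summand $S^1\times S^2$ of $Y$. Each of the other non-split pieces, of which there is at least one, gives a union of irreducible manifolds along incompressible tori. Such a summand is irreducible and has positive first Betti number. It therefore has a taut foliation [Ga], and its product with an interval is a weak symplectic filling of its two boundary components [Bo], [KR]. Cap off one of them as in [El], using a cap with $b^+>0$ and no 1-handles. Taking boundary sums, we obtain a weak filling $A$ of a contact structure on $Y$, with $b^+(A)>0$ and with $H_1(Y)\to H_1(A)$ onto.

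For large $n$, the $(-n)$-framed 2-handles on $b_1,\dots,b_m$ can be attached as Weinstein handles. They give a weak filling $A'$ with $H_1(A')=0$. Its boundary is a homology sphere, so the filling can be made strong [El]. By [Gh, Theorem 2.13 and the remark after it], the relative invariant of a strong filling in its canonical spin$^c$ structure is nonzero in $\widehat{HF}(\partial A')$.

Twist by a class in $H^2(A';\mathbb R)$ with rationally independent periods. Different spin$^c$ structures then have different weights, so the total relative invariant of $A'$ is nonzero. Outside $A$ we may represent this class by $\eta\times I$, with $\eta$ disjoint from the $b_i$. If $x\in\widehat{HF}(Y;\eta)$ is the relative invariant of $A$, we have shown that
$$F^1_{O,-n}\circ\dots\circ F^m_{O,-n}(x)\ne0,$$
where the superscript indicates the curve $b_i$. The 2-handles may be attached in any order. Attach the $i$-th one last, and use Lemma 5 to replace $F^i_{O,-n}$ by $F^i_{J,0}$ without making the result zero. After $m$ such steps we find that $A\cup W_J$ has a nonzero relative invariant in some spin$^c$ structure. By the blow-up formula, so does each of its blow-ups.

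But one of those blow-ups has a closed connected summand containing $A$. A closed manifold with $b^+>0$ induces the zero map on $HF^\infty(S^3)$ [OS, Lemma 8.2], hence on $HF^-(S^3)$ and on $\widehat{HF}(S^3)$. So all relative invariants of that blow-up vanish, a contradiction. ∎

We turn to the second problem. The plan is to build the end from blocks that depend on an integer $n$. A block contains a smooth core disc when $n=0$ and is symplectic when $n=1$, while Seiberg–Witten invariants modulo $p$ see only the residue of $n$.

**Theorem 6.** *Let $M$ be a compact connected smooth 4-manifold and let $Y$ be a component of $\partial M$. For every set $S$ of primes there is a smooth manifold $M_S$ that is homeomorphic to $\operatorname{int}M$ and diffeomorphic to an open subset of it. The set $S$ is determined by the oriented diffeomorphism type of the end of $M_S$ at $Y$, or of its orientation cover if $Y$ is not orientable. Consequently:*

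1. *$\operatorname{int}M$ has continuum many pairwise non-diffeomorphic smoothings. In particular, so does $Y\times\mathbb R$ for every closed 3-manifold $Y$.*
2. *For $M=B^4$, the manifolds $R_S=M_S$ are smoothings of $\mathbb R^4$ that embed in the standard $\mathbb R^4$. If $S\ne S'$, there is no diffeomorphism, of either orientation, between $R_S$ and $R_{S'}$.*

The blocks come from Gompf's infinite order cork [G2]. Let $Q$ be the exterior of the figure-eight knot, with fiber $F$ and longitude $\ell=\partial F$. The fiber is a plumbing of two Hopf bands. Let $\alpha\subset F$ be an arc that cuts $F$ into one of them. Write $S^1$ as a union of two arcs $I$ and $I'$, and put
$$V_n=(Q\times I)\cup_{\partial Q\times I}(T^2\times D^2).$$
Here $\partial(T^2\times D^2)$ is identified with $\partial Q\times S^1$ so that $\partial D^2$ represents $[S^1]+n[\ell]$.

All the $V_n$ have the same boundary, $(Q\times\partial I)\cup(\partial Q\times I')$. It contains the curve
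$$\gamma=(\alpha\times\partial I)\cup(\partial\alpha\times I'),$$
and a disjoint meridian $m$ of the knot, lying in a torus $\partial Q\times\{pt\}$. In $V_0\cong Q\times I$ the curve $\gamma$ bounds the disc $D=(\alpha\times I)\cup(\partial\alpha\times D^2)$. We frame $\gamma$ by $D$, and $m$ by the torus. Twisting $\partial Q\times I'$ along $\ell$, away from $m$, gives a diffeomorphism $V_0\to V_n$ that fixes $m$ but moves $\gamma$.

Let $P_n$ be $V_n$ with a kinky handle, having a single positive kink, attached to $m$. We call $\gamma$ the attaching circle of $P_n$. The tip of $P_n$ is the tip of the kinky handle.

**Lemma 7.** (a) *Attaching a 2-handle to the tip of $P_n$ gives a standard 2-handle with framed attaching circle $\gamma$. For $n=0$ the disc $D$ is its core.*

(b) *The identity map of the boundary extends to a homeomorphism $P_n\to P_0$.*

*Proof.* Attaching a 2-handle to the tip amounts to attaching a 2-handle to $V_n$ along $m$. For $n=0$ this gives $B^3\times I$, where $B^3$ is $Q$ with a 2-handle on the meridian, and $D$ becomes $\alpha\times I$. Closing up $\alpha$ along $\ell$ gives the core of a Hopf band, so $\alpha$ is unknotted in $B^3$. This proves (a) for $n=0$. The diffeomorphism $V_0\to V_n$ extends over the 2-handle, and a diffeomorphism of $S^3$ carries a 0-framed unknot to a 0-framed unknot. So (a) holds for all $n$.

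Since $m$ normally generates $\pi_1(Q)$ and is null-homotopic in the kinky handle, $\pi_1(P_n)=\mathbb Z$. By (a), the $P_n$ are exteriors of discs in $B^4$ with a common boundary knot and with group $\mathbb Z$. Any two such discs are topologically ambiently isotopic rel boundary [CP]. Uniqueness of normal bundles [FQ, §9.3] now gives (b). ∎

Thus an infinite stack of the $P_n$ is a generalized Casson handle in the sense of Casson and of Eli [E].

The *twisting number* of a framed Legendrian knot is its contact framing measured against the given framing. The next lemma is the main point of the construction. Stein structures on infinite order corks are the subject of [Te], but we need control of the particular curve $\gamma$.

**Lemma 8.** *$V_1$ is a Liouville domain in whose boundary $\gamma$ and $m$ are disjoint Legendrian knots with twisting number $0$.*

*Proof.* Let $\varphi$ be the golden ratio. On $T^2=\mathbb R^2/\mathbb Z^2$ use coordinates $\theta=(\theta_1,\theta_2)$, and put $x=\varphi\theta_1+\theta_2$ and $y=\varphi\theta_2-\theta_1$. The 0-surgery on the figure-eight knot is
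$$\Sigma=(T^2\times\mathbb R)\big/(\theta,t)\sim\left(\begin{pmatrix}2&1\\1&1\end{pmatrix}\theta,\ t-2\log\varphi\right).$$
The exterior of the circle $s=\{\theta=0\}$ is $Q$, and $\ell$ is the meridian of $s$. The monodromy is a product of Dehn twists on the two coordinate circles, which are the cores of the Hopf bands. So we may take $\alpha$ to be the part of the circle $\{\theta_2=0\}$ that lies in $Q$.

Take $I=[-1,1]$ with coordinate $r$. The form
$$\lambda=re^t\,dx+e^{-t}\,dy$$
makes $\Sigma\times I$ a Liouville domain; this is the example of [Mi]. The form vanishes on the annulus $s\times I$, whose boundary circles $s_\pm$ are Legendrian. Their contact framings both agree with the framing of $s$ by $\partial_y$. This framing is the meridian $m$, because the monodromy of the figure-eight knot has fractional Dehn twist coefficient zero.

Attach a round Weinstein 1-handle along $s_+$ and $s_-$. It has coordinates $t\in S^1$ and $(u,z,w)\in\mathbb R^3$, Liouville form
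$$\lambda=u\,dt-2z\,dw-w\,dz,$$
and attaching region in $w=\pm1$. We match the orientations of the $t$-circles with that of $s$. The result is a Liouville domain $V_\infty=(Q\times I)\cup(\nu(s)\times S^1)$, which contains the Lagrangian torus $\mathcal T=(s\times I)\cup\{u=z=0\}$. The manifolds $V_n$ are surgeries on $\mathcal T$. The circle $\{u=w=0,\ z>0\}$ in the new boundary is a copy of $m$. It is Legendrian, and along it the contact planes $\ker dw$ are tangent to the torus $\{w=0\}$. So its twisting number is $0$.

To realize $\gamma$ we need a Legendrian copy of the circle $\{\theta_2=0\}$ in each boundary component of $\Sigma\times I$. For $r=1$ the circle itself is Legendrian at the level $e^{-2t}=\varphi$. Call it $a_+$. For $r=-1$, the contact planes near the level $e^{2t}=\varphi$ are $\ker(d\theta_1-v\,d\theta_2)$, where $v$ is a coordinate replacing $t$. For large $h$, define $a_-$ by
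$$\theta_1=\frac{\sigma+\sin\sigma\cos\sigma}{2\pi},\qquad\theta_2=-h\sin\sigma,\qquad v=-\frac{\cos\sigma}{\pi h},\qquad0\le\sigma\le2\pi.$$
It is Legendrian, since $\theta_1'=(\cos^2\sigma)/\pi=v\theta_2'$.

Move $a_+$ to the level $v=0$ and then interpolate linearly to $a_-$. The function $\theta_1$ is strictly increasing on every intermediate curve. So these curves are embedded, and each meets $s$ only at $\sigma=0$. They sweep out an annulus in $\Sigma\times I$, which we frame by $\partial/\partial\theta_2$. Along $a_+$ this vector is never in the contact plane, so $a_+$ has twisting number $0$. Along $a_-$ it is in the contact plane at the two points where $v=0$. There $a_-$ is tangent to $\partial_v$, and each point contributes $-\frac12$. So $a_-$ has twisting number $-1$.

Let $\zeta$ be the tangent vector of these curves at $\sigma=0$. It satisfies $dy(\zeta)<0$ throughout. At $r=\pm1$ we also have $\lambda(\zeta)=0$, and therefore
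$$d\lambda(\zeta,\partial_t)=e^{-t}dy(\zeta)-re^tdx(\zeta)=2e^{-t}dy(\zeta)<0.$$
On the handle, $d\lambda(\partial_u,\partial_t)=1$. We may therefore choose the attaching maps so that, near $s_\pm$, both $a_+$ and $a_-$ run along the $u$-axis $\{t=z=0\}$ in the negative direction. The annulus then extends over the handle by the strip $\{t=z=0\}$. The union is a punctured torus with boundary $\gamma$. Since $\lambda$ vanishes on the strip, $\gamma$ is Legendrian. It is disjoint from $m$, on which $z>0$.

The framing of the annulus can be taken tangent to $s$ near $s\times I$. It then extends by $\partial_t$ over the strip and over the discs $\partial\alpha\times D^2$ in $V_0$, so it induces the given framing of $\gamma$. Along the $u$-axis the contact planes contain $\partial_t$ only at $u=0$, and that point contributes $-\frac12$ to the twisting number of $a_\pm$. The curve $\gamma$ omits these two points, and $u\ne0$ on its two arcs over the handle. Its twisting number is therefore
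$$\left(0+\tfrac12\right)+\left(-1+\tfrac12\right)=0.$$

Finally, the punctured torus meets $\mathcal T$ in a circle $c$. The push-off of $c$ into the punctured torus is the class $[S^1]$ in the definition of $V_n$. The normal field giving this push-off is $\zeta$ on $s\times I$ and $-\partial_u$ on the handle. Since $dy(\zeta)<0$ and $d\lambda(-\partial_y,\partial_t)<0$, this field is homotopic to one on which $d\lambda(\cdot,\partial_t)$ is everywhere negative. So $[S^1]$ is the Lagrangian push-off of $c$. It follows that $V_1$ is obtained from $V_\infty$ by Luttinger surgery [ADK], and it is symplectic with the same form near the boundary. As $H^2(V_1;\mathbb R)=0$ and $H^1(V_1;\mathbb R)\to H^1(\partial V_1;\mathbb R)$ is onto, the Liouville form near the boundary extends to a primitive on all of $V_1$. ∎

Gluing two 4-manifolds along neighborhoods of framed knots amounts to attaching a 1-handle and then a 2-handle along the connected sum of the knots. For Legendrian knots with twisting numbers $t_1$ and $t_2$, the connected sum has twisting number $t_1+t_2+1$. If $t_1+t_2\ge0$, we can stabilize $t_1+t_2$ times and use Weinstein handles. The result is a Liouville domain, and disjoint Legendrian knots keep their twisting numbers.

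A kinky handle with one positive kink is a Stein $S^1\times B^3$ whose attaching circle has twisting number $1$ and whose tip has twisting number $0$ [G1, §3]. So $P_1$ is a Liouville domain whose attaching circle and tip both have twisting number $0$. Copies of $P_1$ can therefore be stacked indefinitely as Liouville domains.

We next define the invariant. It is an analogue, modulo $p$, of the rank of the maps in Gadgil's end Floer homology [Gd], but it uses only closed manifolds. We write $SW$ for the integer Seiberg–Witten invariant, taken to be zero unless the moduli space has dimension zero.

**Definition 9.** Let $W$ be an oriented cobordism between closed connected 3-manifolds. Choose compact connected manifolds $A_1,\dots,A_r$ that fill its incoming end, and $B_1,\dots,B_r$ that cap its outgoing end, all with $b^+\ge1$. On each of them choose a set of spin$^c$ structures. Put
$$m_{ij}=\sum_{\mathfrak s}SW(A_i\cup W\cup B_j,\mathfrak s),$$
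summing over those $\mathfrak s$ whose restrictions to $A_i$ and $B_j$ lie in the chosen sets. The *$p$-rank* $\rho_p(W)$ is the supremum of all $r\ge0$ for which these choices can be made so that $p$ divides $m_{ij}$ exactly when $i\ne j$.

Homology orientations affect only the signs of the $m_{ij}$, so they play no role.

**Lemma 10.** (a) *$\rho_p(W'\cup W\cup W'')\le\rho_p(W)$ for any composition of cobordisms.*

(b) *For each closed connected orientable $Y$ there is an integer $c(Y)$, with $c(S^3)=0$, such that $\rho_p(W)\le c(Y)$ for all $p$ whenever a copy of $Y$ separates the ends of $W$.*

(c) *Replacing a copy of $V_n\subset W$ by $V_{n'}$ does not change $\rho_p(W)$ if $n\equiv n'\pmod p$.*

*Proof.* For (a), absorb $W'$ into the $A_i$ and $W''$ into the $B_j$, and take all spin$^c$ structures that restrict to the chosen sets.

For (b) we may assume by (a) that $W=Y\times I$. Only finitely many spin$^c$ structures contribute to the $m_{ij}$. By the pairing formula of [KM, §3.6 and §27.4], each $A_i$ then determines an element of the reduced monopole Floer homology of $Y$, each $B_j$ determines a homomorphism from this group to $\mathbb Z$, and $\pm m_{ij}$ is the value of the one on the other. The group is finitely generated and vanishes for $S^3$. Let $c(Y)$ be the least number of generators that suffices for both orientations of $Y$.

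For (c) we use the formula of [MMS]. For surgeries on a torus, it says that the sum of $SW$ over all extensions of a given spin$^c$ structure on the complement of the torus is a linear function of the surgery slope. Our slopes are $[S^1]+n[\ell]$, and the $A_i$ and $B_j$ lie in the complement. So, up to sign, each $m_{ij}$ has the form $a_{ij}+nb_{ij}$ with integers $a_{ij}$ and $b_{ij}$. This use of torus surgery follows [FPS]. ∎

*Proof of Theorem 6.* Assume first that $Y$ is orientable. Orient it, and put $r=c(Y)+1$. Choose $N$ with $\partial N=Y$ and $b^+(N)\ge1$, obtained by attaching 2-handles to $B^4$ along a framed link. Make this link Legendrian, and choose $g\geq 1$ so that all its twisting numbers are at least $r-g$.

Let $G_n$ be the boundary sum of $g$ copies of $P_n$, with attaching circle $\gamma\#\dots\#\gamma$. Let $N_n$ be obtained from $N$ by replacing every 2-handle with $G_n$. (Compare the modifications of [AY].) The boundary of $N_n$ and the tips in it do not depend on $n$. A neighborhood of the boundary sum of the discs $D$ is a 2-handle in $G_0$, so $N\subset N_0$. Put
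$$M_0=M\cup_Y(N_0-\operatorname{int}N).$$
Apart from a collar, the new part of $M_0$ is attached along neighborhoods of the belt circles of $N$.

Given $S$, let $n_k$ be the least nonnegative integer such that, for every prime $p\le k$,
$$n_k\equiv0\pmod p\ \text{ if }p\in S,\qquad n_k\equiv1\pmod p\ \text{ if }p\notin S.$$
Obtain $M_k$ from $M_{k-1}$ by adding a collar and attaching $P_{n_k}$ to every tip. Let $Y_k$ be the new boundary component, and let $W_{jk}$ be the cobordism from $Y_j$ to $Y_k$. Define $M_S$ to be the interior of $\bigcup M_k$.

We first identify the topological type. Let $\widehat M_k$ be $M_k$ with 2-handles attached to its tips. By Lemma 7(a), $\widehat M_0\cong M$, and $\widehat M_k\cong\widehat M_{k-1}$ by a diffeomorphism fixing $M_{k-1}$. These identifications embed $M_S$ in $\operatorname{int}M$ as an open subset.

When $n_k=0$, the discs $D$ give an embedding $\widehat M_{k-1}\subset M_k$, and by Lemma 7(a) the complement of $\widehat M_{k-1}$ in $\widehat M_k$ is a product collar. If all the $n_k$ vanish, the union is therefore diffeomorphic to $\operatorname{int}M$. By Lemma 7(b), applied to one block at a time, every $M_S$ is homeomorphic to this union.

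Next we recover $S$. By a *cross-section* we mean a closed connected 3-manifold that cuts off a neighborhood of the end at $Y$. We claim that $p\notin S$ if and only if the following holds.

$(*)$ *There is a cross-section such that the cobordism from it to every cross-section beyond it has $p$-rank greater than $c(Y)$.*

This condition depends only on the oriented end.

Let $p\in S$ and $k\ge p$. By Lemma 10(c), we may compute $\rho_p(W_{k-1,k})$ with $0$ in place of $n_k$. The cobordism then contains a boundary component of $\widehat M_{k-1}$, which is a separating copy of $Y$. So $\rho_p(W_{k-1,k})\le c(Y)$. Any cross-section precedes $Y_{k-1}$ for large $k$, so $(*)$ fails by Lemma 10(a).

Let $p\notin S$ and $k>j\ge p$. By Lemma 10(c), we may compute $\rho_p(W_{jk})$ with $P_1$ in place of every block. Let $A$ be $N_1$ with $j$ further levels of blocks $P_1$ attached. Then $\partial A=Y_j$ and $b^+(A)\ge1$.

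By Lemma 8 and the gluing rule, $A\cup W_{jk}$ is a Liouville domain. Our choice of $g$ requires at least $r-1$ stabilizations when $G_1$ is glued to a component of the link. The signs of these stabilizations are free, so we obtain at least $r$ different rotation numbers. As in [LM], this gives $r$ Liouville structures on $A\cup W_{jk}$ whose first Chern classes are already distinct on $A$.

Close up the $i$-th structure with a concave cap $B_i$ having $b^+\ge1$ [EH]. This gives a closed symplectic manifold $(Z_i,\omega_i)$ with $b^+\ge2$ and canonical spin$^c$ structure $\mathfrak k_i$. In Definition 9 take $A_i=A$ with the single structure $\mathfrak k_i|_A$, and take $B_i$ with the single structure $\mathfrak k_i|_{B_i}$.

Suppose that $\mathfrak s$ agrees with $\mathfrak k_i$ on $B_i$. Since $\omega_i$ is exact on $A\cup W_{jk}$, we have $c_1(\mathfrak s)\cdot[\omega_i]=c_1(\mathfrak k_i)\cdot[\omega_i]$. By Taubes's theorems [T], $SW(Z_i,\mathfrak k_i)=\pm1$, and no other structure satisfying this equality has a nonzero invariant. So the matrix of Definition 9 is diagonal with entries $\pm1$, and $\rho_p(W_{jk})\ge r$. Every cross-section beyond $Y_j$ precedes some $Y_k$. By Lemma 10(a), $(*)$ holds with $Y_j$. This proves the claim.

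If $Y$ is not orientable, choose $N$ for its orientation cover $\widetilde Y$. By general position, neighborhoods of the belt circles project injectively to $Y$, and we attach the same pieces along their images. The embedding and the homeomorphism are obtained as before. The orientation cover of the end is the end constructed for $\widetilde Y$, together with an extra copy of all the pieces along the translated belt circles.

For $p\in S$ the argument is unchanged. For $p\notin S$, note that the extra pieces become a collar when 2-handles are attached to their tips. Hence the cobordism between levels $j$ and $k$ in the cover is a middle portion of the cobordism $W_{jk}$ for $\widetilde Y$, extended by a collar. By Lemma 10(a), its $p$-rank is still at least $r$.

A manifold homeomorphic to $\operatorname{int}M$ has finitely many ends, each with at most two choices of orientation. So it is diffeomorphic to $M_S$ for only finitely many $S$. This proves (1).

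For (2), only orientation-reversing diffeomorphisms remain to be excluded. In $-R_S$, each $W_{k-1,k}$ has negative kinky handles on the curves $m$. After blow-ups these contain 2-handles, by Lemma 4, and then the cobordism contains a separating 3-sphere, by Lemma 7(a). The connected sum and blow-up formulas show that $-W_{k-1,k}$ has $p$-rank $0$ for all $p$. So $(*)$ fails for every prime in $-R_S$. If $R_{S'}\cong-R_S$ as oriented manifolds, then $S'$ is the set of all primes, and by symmetry so is $S$. ∎

**Remark.** For $M=B^4$ we have $r=1$, and we may take $N$ to be a punctured $\mathbb{CP}^2$ and $g=3$. Then $R_S$ is the exterior of three discs in $B^4$, with the stack $P_{n_1}\cup P_{n_2}\cup\cdots$ attached to each meridian and the boundary removed. It is standard exactly when $S$ contains every prime.

Note that Theorem 3 does not decide whether $R$ is exotic when both $L^+$ and $L^-$ are unlinks. An example is a nontrivial slice knot with an unbranched Casson handle whose signs alternate. The theorem does show that such a manifold is not stably exotic with either orientation, so an obstruction that survives blow-ups cannot find a compact set in it that no 3-sphere encloses. Theorem 6 leaves open the case of 4-manifolds that have no collared end.
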